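\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IET}{\mathrm{IET}}
\newcommand{\B}{\mathcal{B}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}

\begin{document}
\title[Interval Exchange Groups]{Interval Exchange Groups: Palindromes, Torsion, and Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two questions about finitely generated groups of interval exchange transformations are answered: Can such a group be an infinite torsion group? Can it have intermediate growth? We give three explicit involutions generating a group with both properties. The proof rests on a desubstitution procedure similar to the one for Arnoux-Rauzy sequences. As an application, the group of interval exchanges contains continuum many pairwise non-isomorphic finitely generated simple torsion groups of intermediate growth.
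\end{abstract}

\maketitle

\section{Introduction}

An interval exchange transformation is a bijection of $[0,1)$ that acts by a translation on each member of a finite partition into half-open intervals. These maps form a group, denoted by $\IET$. Their individual dynamics has been studied for decades. Interest in the subgroups of $\IET$ is more recent and owes much to Katok's question whether one of them is free and non-abelian. Accounts of this subject and its open problems can be found in \cite{cor,dfg1,dfg2,lm}.

Most of what is known limits the possible subgroups. There are no distorted cyclic subgroups \cite{no}, subgroups with Kazhdan's property (T) are finite \cite{dfg1}, and finitely generated torsion-free solvable subgroups are virtually abelian \cite{dfg2}. Three classical families have, to our knowledge, been neither found in $\IET$ nor excluded from it:

\begin{itemize}
\item non-abelian free groups,
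\item infinite finitely generated torsion groups,
\item groups of intermediate growth, that is, finitely generated groups whose growth is neither polynomial nor exponential.
\end{itemize}

The last two items are the problems of Burnside and Milnor for $\IET$. For abstract groups, Grigorchuk's group \cite{g1,g2} solves both. It acts on an interval by piecewise translations, but with infinitely many pieces. This cannot be remedied, since Le Boudec and Matte Bon proved that no finitely generated weakly branch group embeds in $\IET$ \cite{lm}. The closest positive results concern subshifts. Matte Bon embedded the Grigorchuk groups in topological full groups of minimal subshifts \cite{mb}, and Nekrashevych obtained simple torsion groups of intermediate growth from linearly recurrent palindromic subshifts \cite{n1}. In the latter construction, one of two reflections is cut into at least three pieces, all of which accumulate at the same infinite palindrome. Here lies the difficulty for $\IET$: three disjoint finite unions of intervals never accumulate at a common point.

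The purpose of this paper is to show that $\IET$ nevertheless contains infinite finitely generated torsion groups of intermediate growth. Katok's question is not addressed.

Our use of an index sequence follows the treatment of Arnoux-Rauzy subshifts by Damanik and Zamboni \cite{dz}, which builds on \cite{rz}. There, an index sequence directs a sequence of substitutions and a nested family of palindromes, powers are controlled by repeated desubstitution, and linear recurrence corresponds to bounded gaps in the index sequence. We work with a different family of substitutions. Like the Arnoux-Rauzy substitutions \cite{ar,ay}, ours are realized by two piecewise half-turns of a circle, which may be pictured as the contour of a tree; compare \cite{cm}. The new feature is that a single infinite palindrome codes six points of the circle. This leaves room for three pieces, each made of two intervals. Once this model is available, we use Nekrashevych's reflection argument \cite{n1}, in the quantitative form due to Bartholdi, Nekrashevych, and Zheng \cite{bnz}, to bound the inverted orbits of Bartholdi and Erschler \cite{be}. These steps are proved in full.

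The groups are defined in Section~2. Desubstitution and palindromes, torsion, and growth are treated in Sections~3, 4, and 5, the main results being Theorems~\ref{torsionthm} and \ref{growththm}. Section~6 contains the application to simple groups.

\section{Half-Turns and the Definition of the Groups}

This section collects the properties of half-turns that we need and associates a subgroup of $\IET$ with each index sequence.

Let $\Omega = [0,1)$. An \emph{interval set} is a finite union of intervals $[p,q) \subseteq \Omega$, and $|U|$ denotes Lebesgue measure. A non-empty interval set $U$ is identified with a circle by the bijection
$$
\varphi_U : U \to \R / |U| \Z, \quad \varphi_U(y) = |U \cap [0,y)|.
$$
A bijection $f : U \to U'$ between interval sets of equal measure is called a \emph{rotation} if $\varphi_{U'} f \varphi_U^{-1}$ is a rotation of this circle. The \emph{half-turn} of $U$ is the rotation $U \to U$ by $|U|/2$. It is a piecewise translation and an involution without fixed points.

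\begin{lemma}\label{halfturn}
Compositions and inverses of rotations are rotations, and so are restrictions to non-empty interval sets. A rotation $U \to U'$ conjugates the half-turn of $U$ to that of $U'$. If the half-turn of $U$ preserves a non-empty interval set $W \subseteq U$, then it restricts to the half-turn of $W$.
\end{lemma}

\begin{proof}
Rotations are exactly the bijections that preserve measure and cyclic order, which gives the first claim. The second holds because rotations of a circle commute. In the third, the restriction is a rotation of $W$ of order two.
\end{proof}

An \emph{index sequence} is a sequence $(i_n)_{n \ge 1}$ over $\{1,2,3\}$ in which each letter occurs infinitely often. Fix one, and write $n^+ = \min \{ m > n : i_m = i_n \}$.

\begin{lemma}\label{lengths}
There are positive numbers $\lambda_0 > \lambda_1 > \cdots$ such that
\begin{equation}\label{rec}
\lambda_{n-1} = 2 \lambda_n + \lambda_{n^+} \; \mbox{ for } n \ge 1, \qquad \sum_{n \ge 1} \lambda_n = \frac12 .
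\end{equation}
\end{lemma}

\begin{proof}
Given $N$, put $\lambda_N = 1$ and $\lambda_m = 0$ for $m > N$, compute $\lambda_{N-1}, \ldots, \lambda_0$ from the recursion, and divide by $\lambda_0$. A subsequential limit as $N \to \infty$ is a non-negative solution of the recursion with $\lambda_0 = 1$. It obeys $\lambda_n \le \lambda_{n-1}/2$. If $\lambda_n = 0$, then $\lambda_{n^+} = 0$ and hence $\lambda_{n-1} = 0$, so no term can vanish. The series converges, and we rescale.
\end{proof}

Fix such numbers. Divide $[0,1/2)$ into consecutive intervals $J_1, J_2, J_3$ with
$$
|J_a| = \sum_{n : \, i_n = a} \lambda_n .
$$
Let $I_a$ be the interval concentric with $J_a$ whose length is the first term of this sum, and let $I_0 = \Omega \setminus (I_1 \cup I_2 \cup I_3)$. We define involutions in $\IET$ as follows:

\begin{itemize}
\item $s$ is the half-turn of $\Omega$, that is, $sy = y + 1/2 \bmod 1$,
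\item $t$ acts on each of $I_0, I_1, I_2, I_3$ as the half-turn of that set,
\item $b_a$, $1 \le a \le 3$, is the identity on $P_a = J_a \cup s J_a$ and equals $s$ elsewhere.
\end{itemize}
The sets $P_1, P_2, P_3$ partition $\Omega$, so $V = \{ 1, b_1, b_2, b_3 \}$ is a Klein four-group. The group associated with the index sequence is
$$
G = \langle t, b_1, b_2, b_3 \rangle = \langle t, b_1, b_2 \rangle \subseteq \IET .
$$

\noindent\textit{Example.} For $(i_n) = 1,2,3,1,2,3,\ldots$, we can take $\lambda_n$ proportional to $\rho^n$, where $\rho = 0.4746\ldots$ is the positive root of $\rho^4 + 2 \rho = 1$. The generators are then specified by
\begin{equation}\label{example}
|J_a| = \frac{\rho^{a-1}}{2 (1 + \rho + \rho^2)}, \quad |I_a| = (1 - \rho^3) |J_a|, \quad 1 \le a \le 3.
\end{equation}

\section{Desubstitution and Palindromes}

Our aim here is to describe the orbits of $G$ by means of the substitutions $\sigma_1, \sigma_2, \sigma_3$ on $\{0,1,2,3\}$, where
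$$
\sigma_a(0) = 0a0, \quad \sigma_a(a) = 0, \quad \sigma_a(c) = c \; \mbox{ for } c \ne 0,a .
$$
Consider the graph on $\Omega$ with an $s$-edge $\{y, sy\}$ and a $t$-edge $\{y, ty\}$ at each point $y$. An $s$-edge has \emph{color} $a$ if its ends lie in $P_a$. The map $b_a$ fixes these two ends, while the other two non-trivial elements of $V$ exchange them. Thus the components of the graph are the orbits of $G$.

\begin{theorem}\label{tilethm}
Every component is a two-sided infinite path. For each $n \ge 0$, the vertices can be partitioned into finite paths, called $n$-tiles, which begin and end with $t$-edges and have types in $\{0,1,2,3\}$, so that the following holds.
\begin{itemize}
\item[{\rm (i)}] The $0$-tiles of type $c$ are the $t$-edges in $I_c$.
\item[{\rm (ii)}] For $n \ge 1$, an $n$-tile of type $c$ consists of consecutive $(n-1)$-tiles whose types spell $\sigma_{i_n}(c)$. The $s$-edges joining them have color $i_n$.
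\item[{\rm (iii)}] Of any two adjacent $n$-tiles, at least one has type $0$.
\end{itemize}
\end{theorem}

To see what the theorem says, take the example \eqref{example}. Record a $t$-edge by its type and an $s$-edge of color $a$ by $\hat a$. The $n$-tiles of type $0$ then read
$$
w_0 = 0, \quad w_1 = 0 \, \hat 1 \, 1 \, \hat 1 \, 0, \quad w_2 = w_1 \hat 2 \, 2 \, \hat 2 \, w_1, \quad w_3 = w_2 \hat 3 \, 3 \, \hat 3 \, w_2,
$$
and $w_n = w_{n-1} \hat a \, w_{n-4} \, \hat a \, w_{n-1}$ for $n \ge 4$, where $a = i_n$. We observe that $w_{n+6}$ contains three palindromes $w_n \hat 1 w_n$, $w_n \hat 2 w_n$, $w_n \hat 3 w_n$, which differ only at the center. This will be the source of torsion.

We first locate the end vertices of the tiles. Given $a \in \{1,2,3\}$, let $n_1 < n_2 < \cdots$ be the indices with $i_{n_k} = a$. Let $J_{a,k}$ be the interval concentric with $J_a$ of length $\lambda_{n_1} + \cdots + \lambda_{n_k}$, with $J_{a,0} = \emptyset$, and put
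$$
A_{n_k} = s^{k-1} ( J_{a,k} \setminus J_{a,k-1} ).
$$
This defines $A_n \subseteq P_{i_n}$ for every $n \ge 1$, with $|A_n| = \lambda_n$. All the sets $A_n$ and $s A_n$ are pairwise disjoint. For $n \ge 0$, define the interval sets
\begin{align*}
\Omega_n & = \Omega \setminus \bigcup_{1 \le m \le n} (A_m \cup s A_m), \\
I_a^n & = A_m, \; \mbox{ where $m > n$ is minimal with $i_m = a$} \quad (1 \le a \le 3), \\
I_0^n & = \Omega_n \setminus (I_1^n \cup I_2^n \cup I_3^n).
\end{align*}
Then $I_c^0 = I_c$, and $|\Omega_n| \to 0$ by \eqref{rec}. For $a = i_n$ and $c \ne 0,a$, we have
\begin{equation}\label{step}
I_a^{n-1} = A_n, \quad I_a^n = A_{n^+}, \quad I_c^n = I_c^{n-1}, \quad I_0^{n-1} = s A_n \sqcup A_{n^+} \sqcup I_0^n .
\end{equation}
It follows that $|I_0^{n-1}| - |I_0^n| = \lambda_n + \lambda_{n^+} = \lambda_{n-1} - \lambda_n$. Since $|I_0^n|$ and $\lambda_n$ both tend to zero,
\begin{equation}\label{measure}
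|I_0^n| = \lambda_n .
\end{equation}
Let $t_n : \Omega_n \to \Omega_n$ act on each $I_c^n$ as its half-turn, so that $t_0 = t$. One step of desubstitution is carried out in the next lemma.

\begin{lemma}\label{desub}
For $n \ge 1$, the map $t_{n-1}$ exchanges $s A_n$ with $I_0^n$ and preserves $A_{n^+}$. Moreover,
$$
t_n = t_{n-1} \, s \, t_{n-1} \, s \, t_{n-1} \; \mbox{ on } I_0^n, \qquad t_n = t_{n-1} \; \mbox{ on } \Omega_n \setminus I_0^n .
$$
\end{lemma}

\begin{proof}
Let $a = i_n$ and $n = n_k$. The interval $s^k J_{a,k+1}$ meets $I_0^{n-1}$ exactly in $s A_n \cup A_{n^+}$, and $A_{n^+}$ consists of two intervals $N^-$, $N^+$ of equal length at its two ends. By \eqref{step} and \eqref{measure}, the circle $I_0^{n-1}$ is therefore made up of the four consecutive arcs
$$
N^-, \; s A_n, \; N^+, \; I_0^n, \quad \mbox{ of lengths } \quad \tfrac12 \lambda_{n^+}, \; \lambda_n, \; \tfrac12 \lambda_{n^+}, \; \lambda_n .
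$$
Its half-turn exchanges opposite arcs, which is the first assertion. Lemma~\ref{halfturn} now gives $t_n = t_{n-1}$ on $I_a^n = A_{n^+}$, and the same is clear on $I_c^n$ for $c \ne 0,a$. Finally, $f = s \, t_{n-1}$ is a rotation from $I_0^n$ onto $A_n = I_a^{n-1}$. By Lemma~\ref{halfturn}, $t_n = f^{-1} t_{n-1} f$ on $I_0^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tilethm}]
We construct the tiles inductively, in such a way that the pairs of end vertices of the $n$-tiles of type $c$ are exactly the pairs $\{ y, t_n y \}$, $y \in I_c^n$. For $n = 0$, use (i) as the definition.

Suppose the $(n-1)$-tiles are given, and let $a = i_n$. Those of type $a$ have both ends in $A_n$. By Lemma~\ref{desub}, a tile of type $0$ either has one end in $s A_n$ and the other in $I_0^n$, or it has both ends in $A_{n^+} = I_a^n$. Hence the edges $\{y, sy\}$, $y \in A_n$, which have color $a$, join the tiles of type $a$ and the tiles of type $0$ of the first kind into disjoint triples $0a0$. These triples are the $n$-tiles of type $0$. The tiles of type $0$ of the second kind become the $n$-tiles of type $a$, and the remaining tiles keep their types. Lemma~\ref{desub} shows that the end vertices are as required, and (ii) holds by construction.

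Property (iii) follows from $s I_c^n \subseteq I_0^n$ for $c \ne 0$. In particular, each component contains an $n$-tile of type $0$, and thus at least $2^n$ vertices, for every $n$. Since all vertices have degree two, it is a two-sided infinite path.
\end{proof}

An \emph{$n$-double of color $a$} is a path formed by two $n$-tiles of type $0$ and an $s$-edge of color $a$ between them.

\begin{coro}\label{doubles}
Let $n < N$, and let $\Pi$ be an $N$-tile of type $0$. If each letter occurs in $i_{n+1} \ldots i_N$, then $\Pi$ contains $n$-tiles of all types. If each letter occurs there at least twice, then $\Pi$ contains $n$-doubles of all three colors.
\end{coro}

\begin{proof}
By (ii), an $m$-tile of type $0$ begins and ends with an $m'$-tile of type $0$ whenever $m' \le m$. Given $a$, let $m > n$ be minimal with $i_m = a$. If $m \le N$, then $\Pi$ contains an $m$-tile of type $0$. This contains an $(m-1)$-tile of type $a$, which is an $n$-tile of type $a$.

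If $m^+ \le N$, then $\Pi$ contains an $m^+$-tile of type $0$. In it, an edge of color $a$ joins two $(m^+ - 1)$-tiles of types $0$ and $a$. The second of these is an $m$-tile of type $a$, that is, an $(m-1)$-tile of type $0$. Since $m - 1 \ge n$, the edge has an $n$-tile of type $0$ on either side.
\end{proof}

An $n$-tile of type $c$ has $2 h_c^n$ vertices, where $h_c^n$ is the length of $\sigma_{i_1} \circ \cdots \circ \sigma_{i_n}(c)$. Write $h_n = h_0^n$. By induction, $h_c^n$ is odd, $h_c^n \le h_n$, and $2^n \le h_n \le 3^n$. Moreover, $h_a^n = h_{m-1}$ if $m \le n$ is maximal with $i_m = a$, so $h_c^n \to \infty$ for every $c$.

For $1 \le k \le h_c^n$, the \emph{$n$-floor} $F_{c,k}^n$ is the set of points that are the $k$-th vertex, counted from the nearer end, of an $n$-tile of type $c$. It is the image of $F_{c,1}^n = I_c^n$ under an element of $\langle s,t \rangle$, and hence an interval set of measure $|I_c^n|$. The $n$-floors partition $\Omega$. Since all the words $\sigma_a(c)$ are palindromes, they refine the $(n-1)$-floors, and the color of an $s$-edge inside an $n$-tile depends only on the type of the tile and the distance of the edge from either end. We let $\B$ be the Boolean algebra of all sets that are unions of $n$-floors for some $n$.

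\section{Torsion in Interval Exchange Groups}

We now use the three palindromes to show that every element of $G$ has finite order. With Section~6 in mind, we treat a larger group. For $g \in \{ t, b_1, b_2, b_3 \}$ and $U \in \B$ with $gU = U$, let $g_U$ be equal to $g$ on $U$ and to the identity elsewhere. We call $g_U$ a \emph{switch} and denote the group generated by all switches by $\Gamma$. Thus $G \subseteq \Gamma \subseteq \IET$.

\begin{theorem}\label{torsionthm}
For every index sequence, $\Gamma$ is a torsion group. In particular, $G$ is an infinite torsion subgroup of $\IET$ generated by three involutions.
\end{theorem}

Fix a finite set $S$ of switches, and choose $n_0$ such that all the sets $U$ involved are unions of $n_0$-floors. Given $g_1, \ldots, g_L \in S$, a \emph{trajectory} is a sequence $y_0, \ldots, y_L \in \Omega$ with $y_j = g_j y_{j-1}$. It moves along at most one edge in each step, and it is determined by its position at any one time. Let $\delta(L)$ be the largest number of trajectories that visit a common point, the maximum being taken over all words in $S$ of length at most $L$. In the language of \cite{be}, this is the maximal size of an inverted orbit.

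Fix the word $g_1, \ldots, g_L$. For an oriented finite path $\Pi$ with at least one edge, let $T(\Pi) \subseteq \{0, \ldots, L-1\}$ be the set of times $j$ with the following property: the trajectory that is at the first vertex of $\Pi$ at time $j$ reaches the last vertex at some later time, and visits only interior vertices of $\Pi$ in between. These are the starting times of the traverses of \cite{bnz}.

\begin{lemma}\label{mono}
If $\Pi$ is a subpath of $\Pi'$ with the same orientation, then $\# T(\Pi') \le \# T(\Pi)$.
\end{lemma}

\begin{proof}
Let $j \in T(\Pi')$, and follow the corresponding trajectory from time $j$ until it first reaches the last vertex of $\Pi$. The time $m$ of its last visit to the first vertex of $\Pi$ during this period belongs to $T(\Pi)$. From $m$ we recover the trajectory, and then $j$, which is the last time $\le m$ at which the trajectory is at the first vertex of $\Pi'$. So $j \mapsto m$ is injective.
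\end{proof}

Let $n \ge n_0$, and let $\Pi$ be an $n$-tile of type $0$. The effect of a switch from $S$ on an interior vertex of $\Pi$ depends only on the position of that vertex in $\Pi$. The first vertex is sent to the second exactly by the switches $t_U$ with $I_0^n \subseteq U$. Hence $T(\Pi)$ depends neither on the choice of $\Pi$ nor on its orientation, and we denote it by $T_n$. The following lemma is the reflection argument of \cite{n1,bnz}.

\begin{lemma}\label{reflect}
If $n \ge n_0$ and each letter occurs at least twice in $i_{n+1} \ldots i_N$, then $\# T_N \le \frac23 \# T_n$.
\end{lemma}

\begin{proof}
By Corollary~\ref{doubles}, an oriented $N$-tile of type $0$ contains $n$-doubles $\Pi_1, \Pi_2, \Pi_3$ of colors $1,2,3$. Lemma~\ref{mono} gives $\# T_N \le \# T(\Pi_a)$. Also, $T(\Pi_a) \subseteq T_n$ because $\Pi_a$ begins with an $n$-tile of type $0$. It suffices to prove
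\begin{equation}\label{empty}
T(\Pi_1) \cap T(\Pi_2) \cap T(\Pi_3) = \emptyset ,
\end{equation}
for then $3 \, \# T_N \le \sum_a \# T(\Pi_a) \le 2 \, \# T_n$.

Put $h = h_n$, and say that the $k$-th vertex of $\Pi_a$ has \emph{folded position} $\min \{ k, 4h + 1 - k \}$. Suppose a switch from $S$ is applied to a vertex of $\Pi_a$ with folded position $k \ge 2$. The new folded position depends only on $k$ and the switch, and not on $a$. Indeed, the doubles differ only in the color of the middle edge, and both ends of that edge lie in $I_0^n$ and have folded position $2h$.

Assume that $j$ lies in all three sets $T(\Pi_a)$. The three corresponding trajectories have folded position $2$ at time $j+1$. Their folded positions therefore agree up to the first return to $1$, which happens at a common time $j'$. At that time, each trajectory is at the last vertex of its double, so it has passed along the middle edge an odd number of times.

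Consider the steps between $j$ and $j'$ that start from folded position $2h$ and apply a switch $(b_e)_U$ with $I_0^n \subseteq U$. They are the same for all three trajectories. Let $v \in V$ be the product of the elements $b_e$ occurring in these steps, and let $\chi_a : V \to \Z/2\Z$ be the homomorphism with kernel $\{1, b_a\}$. The middle edge of $\Pi_a$ is used in such a step if and only if $\chi_a(b_e) = 1$, and it is used in no other step. Hence $\chi_a(v) = 1$ for $a = 1,2,3$. This is impossible since the three kernels cover $V$, and \eqref{empty} follows.
\end{proof}

\begin{prop}\label{inverted}
Suppose $i_{n_0 + 1} \ldots i_n$ is a concatenation of $k \ge 0$ blocks, each containing every letter at least twice. Then
$$
\delta(L) \le 10 h_n + 2 \left( \tfrac23 \right)^k L \quad \mbox{for every } L.
$$
In particular, $\delta(L)/L \to 0$.
\end{prop}

\begin{proof}
Fix a word of length at most $L$ and a point $z$. Since $\# T_{n_0} \le L$, Lemma~\ref{reflect} gives $\# T_n \le (2/3)^k L$. Consider the $n$-tile containing $z$ together with the next two $n$-tiles on either side. At most $10 h_n$ trajectories start in these five tiles.

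By Theorem~\ref{tilethm}(iii), one of the two tiles on a given side has type $0$. Orient it towards $z$. A trajectory that starts beyond the five tiles on that side and visits $z$ must pass through this tile, so it is at the first vertex of the tile at some time in $T_n$. Distinct trajectories give distinct times. Each side thus contributes at most $\# T_n$ further trajectories, which proves the bound. Since every letter occurs infinitely often, $k$ can be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{torsionthm}]
Write $f \in \Gamma$ as a product $g_L \cdots g_1$ of switches, and let $S$ consist of these switches. By Proposition~\ref{inverted}, there is $N \ge 1$ with $\delta(NL) \le N$. Repeat the word $g_1, \ldots, g_L$ a total of $N$ times. For every $z \in \Omega$, the trajectories starting at $z, f^{-1} z, \ldots, f^{-N} z$ all visit $z$, so two of these $N+1$ points coincide. Hence every point has period at most $N$ under $f$, and $f^{N!} = 1$. The group $G$ is infinite because its orbits are infinite by Theorem~\ref{tilethm}.
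\end{proof}

\section{Intermediate Growth in Interval Exchange Groups}

We turn to growth. For a group with a finite symmetric generating set, let $\gamma(L)$ be the number of elements of word length at most $L$. Our hypothesis on the index sequence is the one that characterizes linear recurrence in the Arnoux-Rauzy case \cite{dz}.

\begin{theorem}\label{growththm}
Suppose each letter occurs in $(i_n)$ with bounded gaps. Then there is $\alpha < 1$ such that every finitely generated subgroup of $\Gamma$ satisfies
$$
\gamma(L) \le \exp ( C L^\alpha )
$$
with some constant $C$. Every infinite finitely generated subgroup of $\Gamma$, and in particular $G$, has intermediate growth. In the example \eqref{example}, one can take $\alpha = 0.92$.
\end{theorem}

We keep the notation $S$, $n_0$, $\delta$ from the previous section. The elements of $\langle S \rangle$ will be counted through their discontinuities.

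\begin{lemma}\label{count}
There is a constant $C$ such that the growth function of $\langle S \rangle$ obeys $\log \gamma(L) \le C \delta(L) \log (2L+1)$ for $L \ge 1$.
\end{lemma}

\begin{proof}
Choose a finite set $D \subset \Omega$ containing $0$ such that each element of $S$ is a translation near every point outside $D$. Let $d = \# D$. Represent $f \in \langle S \rangle$ by a word of length at most $L$, and let $D_f$ be the set of starting points of the trajectories that visit $D$. Then $0 \in D_f$ and $\# D_f \le d \, \delta(L)$.

Near every point outside $D_f$, the map $f$ is a translation. As $f$ is right-continuous, it is a translation on each interval $[p,q)$ between consecutive points of $D_f \cup \{1\}$. Thus $f$ is determined by the set of pairs $(p, fp)$, $p \in D_f$. In the graph, $p$ is within distance $L$ of $D$, and $fp$ is within distance $L$ of $p$. There are at most $d (2L+1)^2$ pairs of this kind, and so
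$$
\gamma(L) \le \left( 1 + d (2L+1)^2 \right)^{d \, \delta(L)} .
$$
The lemma follows by taking logarithms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growththm}]
Choose $q$ such that any $q$ consecutive terms of $(i_n)$ contain each letter at least twice. Choose $\beta > 1$ with $h_n = O(\beta^n)$; the value $\beta = 3$ always works. Proposition~\ref{inverted}, with $n = n_0 + qk$, yields
$$
\delta(L) \le C_1 \beta^{qk} + 2 \left( \tfrac23 \right)^k L \quad \mbox{for every } k \ge 0.
$$
Taking the least $k$ with $(3 \beta^q / 2)^k \ge L$, we find
$$
\delta(L) \le C_2 L^{\alpha_0}, \quad \mbox{where } \alpha_0 = \frac{q \log \beta}{q \log \beta + \log (3/2)} < 1.
$$
By Lemma~\ref{count}, the asserted bound holds for $\langle S \rangle$ with any $\alpha > \alpha_0$. It passes to finitely generated subgroups, and every finitely generated subgroup of $\Gamma$ lies in some $\langle S \rangle$.

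A finitely generated group of polynomial growth is virtually nilpotent by Gromov's theorem \cite{gr}, and hence finite if it is a torsion group. Theorem~\ref{torsionthm} therefore rules out polynomial growth for the infinite finitely generated subgroups of $\Gamma$.

In the example, $q = 6$ and $h_n = 2 h_{n-1} + h_{n-4}$ for $n \ge 4$. We may take $\beta = 1/\rho$, which gives $\alpha_0 < 0.917$.
\end{proof}

For index sequences with unbounded gaps, we only know that $\delta(L) = o(L)$, which does not absorb the logarithm in Lemma~\ref{count}. We leave open whether $G$ has intermediate growth for every index sequence.

\section{Applications to Simple Groups}

In this last section, Theorems~\ref{torsionthm} and \ref{growththm} are combined with general results on groups acting on Cantor sets in order to produce simple examples.

Let $H$ be a group of homeomorphisms of a Cantor set $X$. The action is \emph{expansive} if the translates of finitely many clopen sets generate the Boolean algebra of all clopen sets. Suppose $U$ is clopen, $g_1, g_2 \in H$, and $U, g_1 U, g_2 U$ are disjoint. The associated \emph{$3$-cycle} acts on these three sets by $g_1$, $g_2 g_1^{-1}$, $g_2^{-1}$, respectively, and fixes all other points. Let $\mathsf{A}(H)$ be the group generated by all $3$-cycles.

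\begin{theorem}[Nekrashevych \cite{n2}]\label{nek}
If $H$ is finitely generated and acts minimally and expansively on a Cantor set, then $\mathsf{A}(H)$ is simple and finitely generated.
\end{theorem}

As in \cite{n1}, we shall apply this to a torsion group. Let $X$ be the Stone space of $\B$, whose clopen sets we identify with the elements of $\B$. The algebra $\B$ is countable, and it has no atoms because the measures of the $n$-floors are positive and tend to zero. So $X$ is a Cantor set.

\begin{lemma}\label{action}
The group $\Gamma$ preserves $\B$ and acts faithfully on $X$. The action of $G$ on $X$ is minimal and expansive.
\end{lemma}

\begin{proof}
The map $t$ permutes the $n$-floors, and $b_a$ permutes the floors $F_{c,k}^n$ with $k \ge 2$. The algebra $\B$ contains $\Omega_m$, $A_m$, and $s A_m = \Omega_{m-1} \setminus (\Omega_m \cup A_m)$. Since $b_a$ preserves $\Omega_n$ and maps $A_m$ to $A_m$ or $s A_m$, we also have $b_a I_c^n \in \B$. Thus $G$ preserves $\B$, and hence so does every switch.

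Let $f \ne 1$ be a product of $R$ switches. It moves all points of some interval. The floors $F_{c,k}^n$ with $k \le R$ or $k > h_c^n - R$ have total measure at most $2 R |\Omega_n|$, so for large $n$, $f$ moves a point $y$ outside them. Then $y$ and $fy$ are different vertices of the same half of an $n$-tile, so they lie in different floors. This proves faithfulness.

A non-empty $U \in \B$ contains a floor. By Corollary~\ref{doubles}, it meets every $N$-tile of type $0$ for some $N$. By Theorem~\ref{tilethm}(iii), all points are within bounded distance of $U$ in the graph. Hence finitely many $G$-translates of $U$ cover $\Omega$, and therefore $X$. This proves minimality.

Let $\B'$ be the algebra generated by the $G$-translates of $I_0, \ldots, I_3$. It is $s$-invariant, since $sU$ consists of the points lying in at least two of $b_1 U, b_2 U, b_3 U$. Suppose $\B'$ contains all $I_c^{n-1}$. Then it contains $s A_n$. It also contains $I_0^n = t_{n-1} (s A_n)$, because $t_{n-1} = t (st)^{h_{n-1} - 1}$ on $I_0^{n-1}$. By \eqref{step}, it contains all $I_c^n$. It follows by induction that $\B'$ contains all floors, so $\B' = \B$.
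\end{proof}

\begin{lemma}\label{inside}
As groups of homeomorphisms of $X$, we have $\mathsf{A}(G) \subseteq \Gamma$.
\end{lemma}

\begin{proof}
For $g \in G$ and $U \in \B$ with $gU \cap U = \emptyset$, let $\tau$ be the involution that acts by $g$ on $U$, by $g^{-1}$ on $gU$, and trivially elsewhere. Each $3$-cycle is a product of two such maps, so it is enough to show $\tau \in \Gamma$. Let $g$ be a product of $R$ elements of $\{t, b_1, b_2, b_3\}$. Choose $n$ such that $U$ is a union of $n$-floors and $h_c^n \ge 6R + 2$ for all $c$. Splitting $\tau$ into a product, we may assume $U = F_{c,k}^n$.

Two consecutive $n$-floors of type $c$ are exchanged by a switch. Hence $\Gamma$ contains every permutation of these floors that keeps each point in its own half of its tile. Choose $k'$ with $R < k' \le h_c^n - R$ and $|k' - k| > 2R$, and let $U' = F_{c,k'}^n$. The map $g$ keeps each point of $U'$ in its half-tile, and $g U' = F_{c,k''}^n$ with $|k'' - k'| \le R$. The number of the floor changes by at most one along any edge. So $U' \cup gU'$ is disjoint from $U \cup gU$.

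Let $\pi \in \Gamma$ transpose the floors $U$ and $U'$, and let $\pi' \in \Gamma$ transpose $U'$ and $gU'$, with $\pi' = 1$ if these coincide. Then $f = \pi' g$ agrees with $g$ on $U$ and with the identity on $U'$. Consequently, $\tau = \pi f \pi f^{-1} \pi \in \Gamma$.
\end{proof}

The group $\mathsf{A}(G)$ acts \emph{locally densely}, which means that for every open $W \subseteq X$ and $x \in W$, the orbit of $x$ under the elements supported in $W$ is somewhere dense. Indeed, $Gx \cap W$ is dense in $W$, and $x$ can be sent to any other point of this set by a $3$-cycle supported in $W$. In particular, $\mathsf{A}(G)$ is infinite. Theorems~\ref{torsionthm}, \ref{growththm}, and \ref{nek} now give:

\begin{coro}\label{simple}
For every index sequence, $\mathsf{A}(G)$ is an infinite, finitely generated, simple torsion group that embeds in $\IET$. It has intermediate growth if each letter occurs in $(i_n)$ with bounded gaps.
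\end{coro}

To tell these groups apart, we use a reconstruction theorem.

\begin{theorem}[Rubin \cite{ru}]\label{rubin}
If two groups act faithfully and locally densely on Cantor sets, then every isomorphism between them is induced by a homeomorphism of these sets.
\end{theorem}

\begin{coro}
The group $\IET$ contains continuum many pairwise non-isomorphic finitely generated simple torsion groups of intermediate growth.
\end{coro}

\begin{proof}
Let each letter occur among any $q$ consecutive terms of $(i_n)$. Lebesgue measure on $\B$ defines an $\mathsf{A}(G)$-invariant probability measure on $X$. We claim that it is the only one. Let $\mu$ be such a measure, and let $n$ be large. Invariance under $3$-cycles shows that all $n$-floors of type $c$ have the same mass $m_c^n$. The sets $A_n$ and $s A_n$ are $n$-floors of type $0$, so \eqref{step} gives $m^{n-1} = M_{i_n} m^n$, where $M_a$ is the incidence matrix of $\sigma_a$.

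Every $(n + 2q)$-tile is an $N$-tile of type $0$ for some $N \ge n + q$. By Corollary~\ref{doubles}, the products $M_{i_{n+1}} \cdots M_{i_{n+2q}}$ therefore have positive entries. There are only finitely many of them, so they contract the Hilbert projective metric uniformly. This determines $m^n$ up to a scalar, which is fixed by $\mu(X) = 1$. The claim follows.

By Theorem~\ref{rubin}, the countable set $\Lambda = \{ |U| : U \in \B \}$ thus depends only on the isomorphism class of $\mathsf{A}(G)$. On the other hand, the vector $(|I_0|, \ldots, |I_3|) \in \Lambda^4$ determines the index sequence. Namely, $i_n$ is the letter $a \ne 0$ for which $|I_a^{n-1}|$ is largest, and the vector $(|I_c^n|)_c$ is obtained from $(|I_c^{n-1}|)_c$ by applying $M_{i_n}^{-1}$. So each isomorphism class arises from only countably many of the continuum many index sequences with bounded gaps, and Corollary~\ref{simple} completes the proof.
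\end{proof}

\end{document}
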